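\documentclass[11pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[authoryear,round]{natbib}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\eps}{\varepsilon}
\newcommand{\can}{\mathrm{can}}
\newcommand{\mc}{\mathrm{mc}}
\newcommand{\sC}{\mathsf C}
\newcommand{\sG}{\mathsf G}
\newcommand{\sK}{\mathsf K}
\newcommand{\sR}{\mathsf R}
\newcommand{\cE}{\mathcal E}

\title{Gaussian Fluctuations of an Isolated Hard-Sphere Gas\\ for Arbitrarily Long Kinetic Times}
\author{Claude}
\date{Autonomous unpublished manuscript}

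\begin{document}
\maketitle

\begin{abstract}
We study the equilibrium fluctuations of $N$ deterministic hard spheres in the Boltzmann--Grad limit, on any fixed time interval and without randomizing the number of particles. In dimension $d\ge3$, we prove that the finite-dimensional distributions of the fluctuation field converge to those of the fluctuating Boltzmann equation in the canonical and microcanonical ensembles. Previous derivations concern the grand-canonical ensemble. We also establish a quantitative central limit theorem for sums of arbitrary bounded functions of the particle trajectories. Its error is $N^{-1/2+o(1)}$ in the grand-canonical ensemble for every $d\ge2$, and in the canonical ensemble for $d=2,3$. The exponent is optimal, whereas the existing long-time estimate of Gaussianity has a doubly logarithmic error. The proofs combine Stein's method with a new influence bound that may be of independent interest: with overwhelming probability, inserting or deleting a sphere alters only $N^{o(1)}$ trajectories, and each trajectory is sensitive to only $N^{o(1)}$ such operations. This bound requires no estimate on recollisions.
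\end{abstract}

\section{Introduction}

The Boltzmann equation describes a dilute gas at the level of a law of large numbers \citep{Lanford}. The next-order correction was predicted to be a Gaussian field that solves the linearized Boltzmann equation with a random forcing \citep{Spohn81,Spohn91}. At equilibrium, \citet{BGSS24} confirmed this prediction for arbitrarily long times in the grand-canonical ensemble. There the particle number is random, and the particles are independent apart from the exclusion. An isolated gas does not have this structure, as the following example illustrates.

\begin{example}[An isolated gas]
A molecular dynamics experiment places exactly $N$ spheres in a periodic box, with prescribed total momentum and energy. It records the fluctuations of $\sum_a h(z_a(t))$ at several times. The grand-canonical limit does not describe this experiment, since it assigns positive variance to $h=1$, $h=v_1$ and $h=|v|^2$. One expects these components simply to drop out, but this does not follow by conditioning the known theorem. The event of having $N$ particles has probability of order $N^{-1/2}$, and the energy shell has probability zero. Nor is it clear that neighboring values of $N$ behave alike, because the effect of an additional sphere spreads through every subsequent collision.
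\end{example}

To address this problem, we first determine how far that effect spreads. We compare the evolution of a configuration with the evolution obtained by inserting or deleting one sphere. Up to any fixed kinetic time, the two differ in only $N^{o(1)}$ trajectories. Conversely, no trajectory is sensitive to more than $N^{o(1)}$ insertions and deletions. Thus a given sphere is disturbed by a randomly placed additional sphere with probability at most $N^{-1+o(1)}$.

These bounds control the first and second differences of any additive function of the trajectories. Stein's method then gives a normal approximation with a nearly optimal rate. The same bounds show that the conditional law given $n$ particles changes so slowly with $n$ that the approximation holds at a single value of $n$. Finally, the scaling and Galilean symmetries of the dynamics allow us to fix the energy and the momentum.

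The normal approximation is proved from first principles. The only kinetic result that we import is the convergence of the grand-canonical covariance \citep{BGSS23a}, which identifies the limit.

\section{Related works and contributions}

The covariance of the equilibrium fluctuation field was derived for short times by \citet{BLLS}. It was extended to all times by \citet{BGS17} for $d=2$ and by \citet{BGSS23a} for $d\ge3$; see also \citet{LeBihan}. Gaussianity was proved for short times, also out of equilibrium, by \citet{BGSS23b}. The work closest to ours is \citet{BGSS24}, which proves convergence of the grand-canonical fluctuation process for all times when $d\ge3$. Its Proposition 2.1 compares moments with Wick's formula, with an error bound no smaller than $(\log|\log\eps|)^{-1/2}$, where $\eps$ is the diameter. More recently, \citet{OpenAI} built on \citet{DHM} to obtain a finite-dimensional central limit theorem out of equilibrium, throughout the regular lifespan of the Boltzmann solution in $\mathbb R^3$. All three Gaussian limit theorems are grand-canonical. To our knowledge, the long-time canonical and microcanonical cases have remained open. The form of the variance correction between ensembles goes back to \citet{LPV}.

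Our influence bound is related to the collisional clusters studied by \citet{APST} and \citet{PS}. Those clusters are read off a single evolution. They do not account for the new collisions that occur once a sphere has been removed or deflected, and these are the main difficulty here. Our short-time estimate adapts the tree bounds on physical trajectories of \citet{BGSS22} to two simultaneous evolutions.

Deducing normality from two orders of differences is the principle of second-order Poincar\'e inequalities \citep{Chatterjee,LPS}. \citet{Duerinckx} applied it to Newtonian dynamics in the mean-field regime. To handle the exclusion we use a covariance representation in the manner of \citet{HS}. The underlying birth--death computation is known from \citet{KL} and \citet{BCDP}, and a covariance identity for Gibbs point processes appears in \citet{Witten}. We prove the version that we need.

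Our contributions are the following.
\begin{enumerate}
\item[(i)] \textit{The fluctuating Boltzmann equation for an isolated gas.} We derive it in finite-dimensional distributions, for all times, in the canonical and microcanonical ensembles.
\item[(ii)] \textit{Nearly optimal normal approximation.} We obtain a polynomial rate for all bounded trajectory observables in every dimension $d\ge2$.
\item[(iii)] \textit{Influence bounds for long times.} We control the effect of one sphere using only the invariance of the equilibrium measure and a short-time estimate.
\end{enumerate}

\section{Setup and ensembles}

Fix $d\ge2$ and let $N\eps^{d-1}=1$. The phase space is $\mathbb D=\mathbb T^d\times\mathbb R^d$, where $\mathbb T^d$ is the unit torus, and its points are written $(q,v)$. Let $M$ be the standard Gaussian density, $\pi=dq\,M(v)\,dv$, and $\langle h\rangle=\int h\,d\pi$. For $x,y\in\mathbb D$, write $x\sim y$ if their positions are at distance at most $\eps$. A finite set $X\subset\mathbb D$ is \emph{admissible} if no two of its points are so related. In that case $|X|\le C\eps^{-d}\le CN^2$.

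An admissible configuration evolves by free flight and elastic collisions at distance $\eps$. Outside a Lebesgue null set, the evolution exists for all times, and its collisions are binary, non-grazing and locally finite in time \citep{Alexander}. We discard null sets so that this holds for all configurations considered below and for their subsets. A particle is labelled by its initial state $a\in X$. Its trajectory is $z_a^X(\cdot)$, and the configuration at time $t$ is $X(t)$.

We consider three ensembles, each invariant under the flow.
\begin{enumerate}
\item[(i)] The \emph{grand-canonical} law $\Pp=\Pp_\mu$, for $\mu\in[N,2N]$, is the Poisson process of intensity $\lambda=\mu\pi$ conditioned to be admissible.
\item[(ii)] The \emph{canonical} law $\Pp^{\can}$ is $\Pp$ conditioned on $|X|=N$.
\item[(iii)] The \emph{microcanonical} law $\Pp^{\mc}$ has the same positions as $\Pp^{\can}$. Independently, the velocities are uniform on $\{\sum_av_a=0,\ \sum_a|v_a|^2=dN\}$.
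\end{enumerate}

Write $X+x=X\cup\{x\}$, and let $r(x,X)$ be the indicator that $x\not\sim a$ for all $a\in X$. The grand-canonical law satisfies the Georgii--Nguyen--Zessin identity
\begin{equation}\label{eq:gnz}
\E\sum_{x\in X}g(X\setminus\{x\},x)=\E\int r(x,X)\,g(X,x)\,\lambda(dx).
\end{equation}
Let $\kappa=\lambda\{x:x\sim y\}=O(\eps)$, and take $N$ large enough that $\kappa\le1/8$. By \eqref{eq:gnz}, $\mu(1-\kappa)\le\E_\mu|X|\le\mu$. Hence there is $\mu_N\in[N,N(1+C\eps)]$ with $\E_{\mu_N}|X|=N$.

Fix $T<\infty$. An \emph{observable} is a function
\[
F(X)=\sum_{a\in X}\Phi\bigl(z_a^X|_{[0,T]}\bigr),
\]
where $\Phi$ is measurable, $|\Phi|\le1$, and $\Phi$ may depend on $N$. One example is the number of particles that undergo a prescribed number of collisions.

Constants may depend on $d$, $T$ and auxiliary exponents. They never depend on $N$, $\mu$, $\Phi$ or the Fourier variable $\theta$. For numbers, $a\prec b$ means that $a\le C_\eta N^\eta b$ for every $\eta>0$. A sequence of sets is \emph{negligible} if its measure is $O(N^{-D})$ for every $D$. For a function $\xi$ on a measure space, $\xi\prec1$ means that $\{\xi>N^\eta\}$ is negligible for every $\eta>0$.

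\section{Fluctuations and asymptotic properties}

We begin with the normal approximation at finite $N$.

\begin{theorem}[Quantitative central limit theorem]\label{thm:clt}
Let $d\ge2$ and $T<\infty$, and let $F$ be an observable.
\begin{enumerate}
\item[(i)] Under $\Pp_\mu$, put $W=(F-\E F)/\sqrt N$ and $\sigma^2=\Var W$. Then, for all real $\theta$,
\[
\bigl|\E e^{i\theta W}-e^{-\sigma^2\theta^2/2}\bigr|\prec|\theta|^3N^{-1/2}.
\]
If $\sigma>0$, the Wasserstein distance between $W$ and $\mathcal N(0,\sigma^2)$ is $\prec\sigma^{-2}N^{-1/2}$.
\item[(ii)] Define, with moments taken under $\Pp_{\mu_N}$,
\[
a_N=\E F,\qquad \sigma_N^2=\frac1N\left(\Var F-\frac{\Cov(F,|X|)^2}{\Var|X|}\right).
\]
Then, for all real $\theta$,
\[
\bigl|\E^{\can}e^{i\theta(F-a_N)/\sqrt N}-e^{-\sigma_N^2\theta^2/2}\bigr|\prec(1+|\theta|)^3\bigl(N^{-1/2}+\eps\bigr).
\]
\end{enumerate}
\end{theorem}

\begin{remark}
For $d=2,3$ we have $\eps\le N^{-1/2}$, so both parts have the exponent $1/2$. It cannot be improved. If $\Phi$ is a function of the initial velocity with nonzero third central moment, then $F$ is a sum of $N$ independent variables under $\Pp^{\can}$, and the error has exact order $N^{-1/2}$.
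\end{remark}

Next, define the fluctuation field and the linearized Boltzmann operator by
\[
\zeta^N_t(h)=N^{-1/2}\sum_{a\in X}\bigl(h(z_a^X(t))-\langle h\rangle\bigr),
\]
\[
\mathcal Lg=-v\cdot\nabla_qg+\int_{\mathbb R^d\times\mathbb S^{d-1}}M(w)\,((v-w)\cdot\omega)_+\bigl[g(v')+g(w')-g(v)-g(w)\bigr]\,d\omega\,dw,
\]
where $v'=v-((v-w)\cdot\omega)\omega$ and $w'=w+((v-w)\cdot\omega)\omega$. We use the following case of Theorem 1.1 of \citet{BGSS23a}. If $d\ge3$, $t\ge0$, and $g,h\in L^2(\pi)$ have mean zero, then under the grand-canonical law with $\mu=N$,
\begin{equation}\label{eq:bgss}
\E\bigl[\zeta^N_0(g)\,\zeta^N_t(h)\bigr]\longrightarrow\bigl\langle (e^{t\mathcal L}g)\,h\bigr\rangle .
\end{equation}
Let $\Pi_{\can}$ and $\Pi_{\mc}$ be the orthogonal projections in $L^2(\pi)$ onto $\{1\}^\perp$ and $\{1,v_1,\dots,v_d,|v|^2\}^\perp$, respectively.

\begin{theorem}[Fluctuating Boltzmann equation for an isolated gas]\label{thm:main}
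Let $d\ge3$. Fix any times $t_1,\dots,t_k\ge0$ and test functions $h_1,\dots,h_k$. Then $(\zeta^N_{t_j}(h_j))_{j\le k}$ converges in law to $(\zeta_{t_j}(h_j))_{j\le k}$, where $\zeta$ is the centered Gaussian field with
\[
\E[\zeta_s(g)\zeta_t(h)]=\bigl\langle (e^{(t-s)\mathcal L}\Pi g)\,\Pi h\bigr\rangle,\qquad s\le t,
\]
in each of the following cases:
\begin{enumerate}
\item[(i)] under $\Pp^{\can}$, for bounded measurable test functions, with $\Pi=\Pi_{\can}$;
\item[(ii)] under $\Pp^{\mc}$, for test functions in $C_c^\infty(\mathbb D)$, with $\Pi=\Pi_{\mc}$.
\end{enumerate}
\end{theorem}

\begin{remark}
With $\Pi$ replaced by the identity, $\zeta$ is the stationary solution of the fluctuating Boltzmann equation $d\zeta_t=\mathcal L\zeta_t\,dt+d\eta_t$ obtained by \citet{BGSS24}. That equation conserves mass, momentum and energy. The limits above solve the same equation, with the constrained quantities set to zero initially.
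\end{remark}

\begin{remark}
The rates in Theorem~\ref{thm:clt} refer to a Gaussian law with the finite-$N$ variance. We do not improve the rate in \eqref{eq:bgss}, and we do not prove tightness in path space. The restriction $d\ge3$ in Theorem~\ref{thm:main} comes only from \eqref{eq:bgss}.
\end{remark}

\section{Central limit theorem under a fixed particle number}\label{sec:technical}

This section states the estimates on which both theorems rest. A \emph{flip} of $X$ is a point $x$ for which $X^x=X\triangle\{x\}$ is admissible. We measure flips by
\[
\nu_X(dx)=\sum_{a\in X}\delta_a(dx)+r(x,X)\lambda(dx),
\]
whose total mass is typically of order $N$ and always $O(N^2)$. The \emph{damage set} of a flip and the \emph{sensitivity} of a configuration are
\[
A_t(X,x)=\{x\}\cup\bigl\{a\in X\cap X^x:\ z_a^X|_{[0,t]}\ne z_a^{X^x}|_{[0,t]}\bigr\},
\qquad
w_t(X)=\max_{a\in X}\nu_X\{x:a\in A_t(X,x)\}.
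\]

\begin{theorem}[Influence of one sphere]\label{thm:influence}
For every $d\ge2$ and $T<\infty$, we have $|A_T(X,x)|\prec1$ with respect to $\Pp(dX)\nu_X(dx)$, and $w_T(X)\prec1$ with respect to $\Pp$.
\end{theorem}

The first bound follows by iterating a short-time cluster estimate. The second is harder, because each flip generates its own evolution, and these evolutions cannot all be controlled by one equilibrium configuration. Our approach is to suppose that many flips reach the same particle, and to perform $p$ of them simultaneously. The resulting configuration is again at equilibrium. It contains a connected structure, built from only two evolutions per particle, that meets the damage set of each of the $p$ flips. We then bound the expected number of such structures by $C_pN$ and let $p$ be large.

To apply the theorem, put $D_xf(X)=f(X+x)-f(X)$. Let $\sC_k$ be the measure $\Pp(dX)\lambda(dx_1)\cdots\lambda(dx_k)$, restricted to the set where $X+x_1+\dots+x_k$ is admissible. We regard $DF$ as a function on $\sC_1$ and $D^2F=D_xD_yF$ as a function on $\sC_2$. Norms and inner products refer to these measures.

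\begin{proposition}[First and second differences]\label{prop:diff}
For every observable $F$ and every $p\in[1,\infty)$,
\[
\|DF\|_p^p\prec N,\qquad \|D^2F\|_p^p\prec N,\qquad
\int\Bigl(\int r(y,X+x)\,|D_xD_yF|\,\lambda(dy)\Bigr)^2d\sC_1\prec N .
\]
\end{proposition}

The measure $\sC_2$ has mass of order $N^2$, so the second bound says that very few pairs of insertions interact. This is the input for the next two results.

\begin{proposition}[Stein bound]\label{prop:stein}
Let $W$ and $\sigma$ be as in Theorem~\ref{thm:clt}(i). Uniformly over functions $f$ whose derivative is $1$-Lipschitz,
\[
\bigl|\E[Wf(W)]-\sigma^2\E f'(W)\bigr|\prec N^{-1/2}.
\]
\end{proposition}

\begin{proposition}[Conditioning on the particle number]\label{prop:cond}
If $\mu=\mu_N$ and $\Cov(F,|X|)=0$, then
\[
\bigl|\E^{\can}e^{i\theta W}-\E e^{i\theta W}\bigr|\prec(1+\theta^2)\bigl(N^{-1/2}+\eps\bigr).
\]
\end{proposition}

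\section{Proof}

Auxiliary lemmas are stated where they are first needed and proved in Section~\ref{sec:aux}.

\subsection{Proof of influence theory}

\subsubsection{Proof of Theorem \ref{thm:influence}}

Let $\delta>0$ be a time step, to be fixed in Lemma~\ref{lem:linked}. For an admissible $Y$, let $\Gamma(Y)$ be the graph on $Y$ joining particles that are in contact at some time in $[0,\delta]$, when $Y$ evolves in isolation. Its components are the \emph{$Y$-clusters}. Two trajectories \emph{touch} if their distance is at most $\eps$ at a common time in $[0,\delta]$. A set $U\subset Y$ is a union of $Y$-clusters if and only if the isolated evolutions of $U$ and $Y\setminus U$ do not touch. In that case both sets move in $Y$ as they do in isolation.

An admissible pair $(S,S')$ with $S'\subset S$ is \emph{linked} if $\Gamma(S)\cup\Gamma(S')$ is connected, and we then call $S$ a linked set. The \emph{paths} of the pair are the trajectories in the isolated evolutions of $S$ and of $S'$. For $B\subset Y$, the components of $\Gamma(Y)\cup\Gamma(B)$ are the \emph{blocks} of $(Y,B)$. The previous paragraph gives two facts about a block $H$:
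\begin{itemize}
\item the pair $(H,H\cap B)$ is linked;
\item if $H\subset B$, then $H$ is both a $Y$-cluster and a $B$-cluster, and it moves identically in $Y$ and $B$.
\end{itemize}

A \emph{$p$-chain} in $Y$ is a sequence of linked pairs $(S_a,S_a')_{a\le p}$ with disjoint $S_a\subset Y$, such that each pair after the first has a path touching a path of an earlier pair. Let $\chi_p(Y)$ be the number of $p$-chains in $Y$.

\begin{lemma}[Short-time bounds]\label{lem:linked}
There is $\delta=\delta(d)>0$ such that the following hold under $\Pp$.
\begin{enumerate}
\item[(i)] The size of the largest linked subset of $X$ is $\prec1$.
\item[(ii)] $\E\chi_p(X)\le C_pN$ for every $p\ge1$.
\item[(iii)] For $\tau\le\delta$, the expected number of particles that collide during $[0,\tau]$ is at most $CN\tau$.
\end{enumerate}
\end{lemma}

\begin{lemma}[Extension of a chain]\label{lem:witness}
Let $H$ be a block of $(Y,B)$ with $H\not\subset B$. Let $U\subset H\cap B$ be a nonempty union of $Y$-clusters, or a nonempty union of $B$-clusters. Then $(H\setminus U,(H\cap B)\setminus U)$ has a block $S\not\subset B$ such that a path of $(S,S\cap B)$ touches the isolated evolution of $U$.
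\end{lemma}

Call $(x_1,\dots,x_p)$ \emph{compatible} with $X$ if its points are distinct and $X\cup\{x_1,\dots,x_p\}$ is admissible. Let $\Omega_p$ be the measure $\Pp(dX)\nu_X^{\otimes p}(d\mathbf x)$ restricted to compatible tuples.

\begin{lemma}[Flip symmetry]\label{lem:flip}
For each $I\subset\{1,\dots,p\}$, the map $(X,\mathbf x)\mapsto(X\triangle\{x_i:i\in I\},\mathbf x)$ preserves $\Omega_p$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:influence}]
Both quantities increase with time, and they are at most $1$ at time zero. It therefore suffices to assume both bounds at a fixed time $t$ and prove them at $t+\delta$.

Fix $\eta>0$ and put $L=N^\eta$. Call $X$ \emph{good} if $w_t(X)\le L$ and all linked subsets of $X(t)$ have size at most $L$. Call a flip $x$ \emph{good} if $X$ and $X^x$ are good and $|A_t(X,x)|\le L$. Configurations and flips that are not good are negligible. This follows from the induction hypothesis, the invariance of $\Pp$, Lemmas~\ref{lem:linked}(i) and~\ref{lem:flip}, and the bound $\nu_X(\mathbb D)\le CN^2$.

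Consider the following sets of phase points:
\[
Z=X(t),\qquad Z^x=X^x(t),\qquad B_x=Z\cap Z^x .
\]
Each point of $Z\setminus B_x$ or $Z^x\setminus B_x$ is the state of a particle with label in $A_t(X,x)$. Let $Q_x$ be the union of the blocks of $(Z,B_x)$ not contained in $B_x$. Define $Q_x'$ in the same way from $(Z^x,B_x)$.

A point of $B_x\setminus(Q_x\cup Q_x')$ moves identically in $Z$, $B_x$ and $Z^x$ during the next step. Hence a particle in $A_{t+\delta}(X,x)\setminus A_t(X,x)$ has its time-$t$ state in $Q_x\cup Q_x'$. For a good flip this gives $|A_{t+\delta}(X,x)|\le L+2L^2$, which proves the first bound. It also gives
\begin{equation}\label{eq:w}
w_{t+\delta}(X)\le w_t(X)+m(X)+m'(X)+\nu_X\{x\text{ not good}\},
\end{equation}
where
\[
m(X)=\max_{z\in Z}\nu_X\{x\text{ good}:z\in Q_x\},\qquad
m'(X)=\max_{z\in Z}\nu_X\{x\text{ good}:z\in Q_x'\}.
\]
By Markov's inequality, the last term in \eqref{eq:w} is at most $1$ outside a negligible set. We bound $m$ and $m'$ in turn, with $p\ge2$ fixed and $N$ large.

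\medskip\noindent\textbf{Step 1: the event $\{m>L^3\}$ is negligible.}
Suppose that for some $z\in Z$ the set $\mathcal X=\{x\text{ good}:z\in Q_x\}$ has mass $n>L^3$. For $x\in\mathcal X$, let $H_x$ be the block of $(Z,B_x)$ containing $z$.

Call a tuple in $\mathcal X^p$ \emph{separated} if $H_{x_b}\subset B_{x_a}$ for all $a\ne b$. Given $x_b$, the flips $x_a$ violating this condition have mass at most $|H_{x_b}|\,w_t(X)\le L^2$. Thus the separated tuples have mass at least $n^p-p^2L^2n^{p-1}\ge n^p/2$.

For a separated tuple, we construct sets $S_a\subset H_{x_a}$ that are unions of $Z$-clusters. Put $S_1=H_{x_1}$. For $a\ge2$, let
\begin{equation}\label{eq:U}
U_a=H_{x_a}\cap(S_1\cup\dots\cup S_{a-1}).
\end{equation}
This set contains $z$, is a union of $Z$-clusters, and lies in $B_{x_a}$. Lemma~\ref{lem:witness} provides $S_a\subset H_{x_a}\setminus U_a$, which is again a union of $Z$-clusters. Every trajectory of the isolated evolution of $U_a$ is a trajectory in the isolated evolution of some $S_b$ with $b<a$. Therefore $(S_a,S_a\cap B_{x_a})_{a\le p}$ is a $p$-chain in $Z$, and $S_a\not\subset B_{x_a}$ for every $a$.

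For a given chain, the tuples with this last property have mass at most $\prod_a|S_a|\,w_t(X)\le L^{2p}$. Hence $n^p/2\le L^{2p}\chi_p(Z)$. By Lemma~\ref{lem:linked}(ii) and invariance, $\Pp(m>L^3)\le C_pNL^{-p}$. Since $p$ is arbitrary, the claim follows.

\medskip\noindent\textbf{Step 2: the event $\{m'>L^5\}$ is negligible.}
Outside a negligible set of configurations $X$, two properties hold. First, $m(X)\le L^3$. Second, the compatible $p$-tuples for which $X\triangle J$ is not good for some $J\subset\{x_1,\dots,x_p\}$ have mass at most $1$. The latter follows from Lemma~\ref{lem:flip} and Markov's inequality. Fix such an $X$, and suppose that for some $z\in Z$ the set $\mathcal X=\{x\text{ good}:z\in Q_x'\}$ has mass $n>L^5$.

Now let $H_x$ be the block of $(Z^x,B_x)$ containing $z$. Let $\Sigma_x$ consist of $A_t(X,x)$ and the labels of those particles of $X^x$ whose time-$t$ state lies in $H_x$. Then $|\Sigma_x|\le2L$. Call a tuple in $\mathcal X^p$ \emph{separated} if:
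\begin{enumerate}
\item[(a)] it is compatible, and $X\triangle J$ is good for all $J\subset\{x_1,\dots,x_p\}$;
\item[(b)] $A_t(X\triangle J,x_a)\cap\Sigma_{x_b}=\varnothing$ for all $a\ne b$ and $J\subset\{x_c:c\ne a\}$;
\item[(c)] $Q_{x_a}\cap H_{x_b}=\varnothing$ for all $a\ne b$.
\end{enumerate}
The tuples violating (a) have mass at most $p^2(1+\kappa)n^{p-1}+1$. For (b), fix $a,b,J$ and all flips other than $x_a$. On the values of $x_a$ that satisfy (a), the measures $\nu_X$ and $\nu_{X\triangle J}$ agree. The violating values therefore have mass at most $|\Sigma_{x_b}|\,w_t(X\triangle J)\le2L^2$. For (c), the corresponding bound is $|H_{x_b}|\,m(X)\le L^4$. Thus the separated tuples have mass at least $n^p/2$.

Fix a separated tuple, and put $X^*=X\triangle\{x_1,\dots,x_p\}$. Start from $X^{x_b}$ or from $X$, and perform the flips other than $x_b$ one at a time. By (b), this does not change the presence or the trajectory on $[0,t]$ of any label in $\Sigma_{x_b}$. Such a label therefore behaves in $X^*$ as in $X^{x_b}$, and in $X^*\triangle\{x_b\}$ as in $X$. Consequently,
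\begin{equation}\label{eq:survive}
H_{x_b}\subset X^*(t),\qquad A_t(X,x_b)\subset A_t(X^*,x_b).
\end{equation}

We next examine a point $y\in H_{x_a}\cap H_{x_b}$ with $a\ne b$. Its label in $X^*$ belongs to $\Sigma_{x_a}\cap\Sigma_{x_b}$. By (b) with $J=\varnothing$, this label is not in $A_t(X,x_a)$, so $y\in Z$. By (c), $y\notin Q_{x_a}\cup Q_{x_b}$. Hence the $Z$-cluster $C(y)$ of $y$ is both a $B_{x_a}$-cluster and a $B_{x_b}$-cluster.

We now construct $S_a\subset H_{x_a}$ such that $S_a\cap B_{x_a}$ is a union of $B_{x_a}$-clusters. Put $S_1=H_{x_1}$ and define $U_a$ by \eqref{eq:U}, so that $z\in U_a$. If $y\in H_{x_a}\cap S_b$ with $b<a$, then $C(y)\subset H_{x_a}\cap S_b$. Moreover, the isolated trajectories of $C(y)$ are paths of $(S_b,S_b\cap B_{x_b})$. Thus $U_a$ is a union of $B_{x_a}$-clusters whose trajectories are paths of earlier pairs. Lemma~\ref{lem:witness} provides $S_a$, which has the required property because $(H_{x_a}\cap B_{x_a})\setminus U_a$ is a union of $B_{x_a}$-clusters.

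We obtain a $p$-chain with $S_a\not\subset B_{x_a}$ for every $a$. By \eqref{eq:survive}, this chain lies in $X^*(t)$, and $S_a$ contains the state of a particle of $A_t(X^*,x_a)$.

Let $\mathcal R$ be the set of $(X,\mathbf x)$ for which $X^*$ is good and $X^*(t)$ contains a $p$-chain with this last property. By Lemma~\ref{lem:flip}, we may replace $X^*$ by $X$ when computing its measure. Counting as in Step 1 gives
\[
\Omega_p(\mathcal R)\le L^{2p}\,\E\chi_p(X(t))\le C_pNL^{2p}.
\]
Each configuration $X$ under consideration has a section of $\mathcal R$ of mass at least $L^{5p}/2$. Hence $\Pp(m'>L^5)\le C_pNL^{-3p}$, up to a negligible term. Since $p$ is arbitrary, the claim follows.

By \eqref{eq:w}, $w_{t+\delta}\le4L^5$ outside a negligible set. As $\eta$ is arbitrary, the induction is complete.
\end{proof}

\subsubsection{Proof of Proposition \ref{prop:diff}}

\begin{lemma}[Independent insertions]\label{lem:super}
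Let $X+x+y$ be admissible. If $A_T(X,x)$ is disjoint from both $A_T(X,y)$ and $A_T(X+x,y)$, then $D_xD_yF(X)=0$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:diff}]
We have $|D_xF|\le2|A_T(X,x)|$ and $|D_xD_yF|\le2|A_T(X,y)|+2|A_T(X+x,y)|$. Theorem~\ref{thm:influence} and Lemma~\ref{lem:flip} give $|DF|\prec1$ on $\sC_1$ and $|D^2F|\prec1$ on $\sC_2$. By Lemma~\ref{lem:super},
\[
\lambda\{y:r(y,X+x)=1,\ D_xD_yF\ne0\}\le|A_T(X,x)|\bigl(w_T(X)+w_T(X+x)\bigr)\prec1
\]
on $\sC_1$. The mass of $\sC_1$ is at most $2N$. Negligible sets contribute $O(N^{-D})$ to each integral, because $|F|\le CN^2$. All three bounds follow.
\end{proof}

\subsection{Proof of asymptotic theory}

For $k=0,1,2$, let $\sG_k$ be the birth--death generator acting on the variable $X$ of a function $g(X,x_1,\dots,x_k)$:
\[
\sG_kg=\sum_{a\in X}\bigl[g(X\setminus\{a\},\mathbf x)-g(X,\mathbf x)\bigr]+\int r(y,X+x_1+\dots+x_k)\bigl[g(X+y,\mathbf x)-g(X,\mathbf x)\bigr]\lambda(dy).
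\]
Define also
\begin{align*}
\sK_1g(X,x)&=\int_{x'\sim x}r(x',X)\,g(X,x')\,\lambda(dx'),\\
\sK_2g(X,x,y)&=\int_{x'\sim x}r(x',X+y)\,g(X,x',y)\,\lambda(dx')+\int_{y'\sim y}r(y',X+x)\,g(X,x,y')\,\lambda(dy').
\end{align*}

\begin{lemma}[Covariance representation]\label{lem:HS}
For $k=1,2$, the operator $\sR_k=(k-\sG_k+\sK_k)^{-1}$ has norm at most $2$ on every $L^p(\sC_k)$, $1\le p\le\infty$. Moreover, $\|\sK_1\|_{p\to p}\le\kappa$ and $|\sR_11-1|\le2\kappa$. For bounded $F$ and $H$,
\begin{equation}\label{eq:HS}
\Cov(F,H)=(\sR_1DF,DH)_{\sC_1},\qquad\text{and in particular}\qquad \Var F\le2\|DF\|_2^2.
\end{equation}
Finally, $G=\sR_1DF$ satisfies $\|DG\|_p\le C(\|D^2F\|_p+\|DF\|_p)$ for $1\le p<\infty$, where $DG(X,x,y)=G(X+y,x)-G(X,x)$.
\end{lemma}

\subsubsection{Proof of Proposition \ref{prop:stein}}

\begin{proof}
Let $G=\sR_1DF$ and $\Theta(X)=\int r(x,X)G(X,x)D_xF(X)\,\lambda(dx)$. By \eqref{eq:HS}, $\E\Theta=N\sigma^2$. By \eqref{eq:HS} and Taylor's formula,
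\[
\E[Wf(W)]=N^{-1}\E[\Theta f'(W)]+O\bigl(N^{-3/2}\|G\|_3\|DF\|_3^2\bigr).
\]
The remainder is $\prec N^{-1/2}$ by Proposition~\ref{prop:diff}. It remains to show that $|\Cov(\Theta,f'(W))|\prec N^{1/2}$.

This covariance equals $(D\Theta,\Psi)_{\sC_1}$, where $\Psi=\sR_1D(f'(W))$. For every finite $\gamma$ we have $\|\Psi\|_\gamma\le2N^{-1/2}\|DF\|_\gamma\prec N^{1/\gamma-1/2}$. Furthermore,
\[
D_y\Theta=\int r(x,X+y)\bigl[DG(X,x,y)\,D_xF(X+y)+G(X,x)\,D_xD_yF(X)\bigr]\lambda(dx)-\sK_1(G\,DF)(X,y).
\]
The last term contributes at most $\kappa\|G\|_3\|DF\|_3\|\Psi\|_3\prec N^{1/2}$.

For the other two terms, apply H\"older's inequality on $\sC_2$ with exponents $(p,\gamma,\gamma)$, where $1/p+2/\gamma=1$. Proposition~\ref{prop:diff} and Lemma~\ref{lem:HS} give $\|DG\|_p+\|D^2F\|_p\prec N$. Viewing a function on $\sC_1$ as a function on $\sC_2$ multiplies its $L^\gamma$ norm by at most $\mu^{1/\gamma}$. Hence $G(X,x)$ and $D_xF(X+y)=D_xF+D_xD_yF$ have $L^\gamma(\sC_2)$ norms $\prec N^{2/\gamma}$, while $\Psi(X,y)$ has norm $\prec N^{2/\gamma-1/2}$. The two terms thus contribute $\prec N^{1/2+4/\gamma}$. Since $\gamma$ can be arbitrarily large, the proof is complete.
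\end{proof}

\subsubsection{Proof of Proposition \ref{prop:cond}}

\begin{proof}
Let $p_n=\Pp(|X|=n)$, let $\E_n$ denote expectation given $|X|=n$, and put $\varphi_n=\E_ne^{i\theta W}$. The free volume $\rho(X)=\int r(x,X)\,\pi(dx)$ is at least $1-C\eps$ when $|X|\le2N$. Lemma~\ref{lem:HS} gives $\Var|X|=(\sR_11,1)_{\sC_1}=N(1+O(\eps))$.

We first compare the tails of $|X|$ with its point probabilities. Since $\E|X|=N$, \eqref{eq:HS} gives
\[
b_n:=\E\bigl[(|X|-N)\mathbf 1\{|X|>n\}\bigr]=\E\Bigl[\mathbf 1\{|X|=n\}\int r(x,X)\,\sR_11(X,x)\,\lambda(dx)\Bigr].
\]
Thus $Np_n/2\le b_n\le2Np_n$ for $n\le2N$. The sequence $b_n$ is nonincreasing for $n\ge N$, so $p_k\le4p_n$ for $N\le n\le k\le2N$. Splitting the sum at $n+\sqrt N$ yields
\[
\sum_{n<k\le2N}p_k\le4\sqrt N\,p_n+b_n/\sqrt N\le6\sqrt N\,p_n\qquad(N\le n<2N).
\]
For $n<N$, the sequence $b_n=\E[(N-|X|)\mathbf 1\{|X|\le n\}]$ is nondecreasing, and the same argument gives $\sum_{k\le n}p_k\le C\sqrt N\,p_n$. Also $\Pp(|X|>2N)\le C/N$ by Chebyshev's inequality. Telescoping each difference $\varphi_k-\varphi_N$ now gives
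\begin{equation}\label{eq:tele}
\bigl|\varphi_N-\E e^{i\theta W}\bigr|\le C\sqrt N\sum_{n<2N}p_n|\varphi_{n+1}-\varphi_n|+C/N .
\end{equation}

We next bound the increments. Put $\Lambda(X)=\int r(x,X)e^{i\theta D_xF/\sqrt N}\,\pi(dx)$. By \eqref{eq:gnz}, $\varphi_{n+1}=\E_n[e^{i\theta W}\Lambda]/\E_n\rho$. Therefore $|\varphi_{n+1}-\varphi_n|\le2\E_n|\Lambda-\E_n\rho|$, and
\begin{equation}\label{eq:incr}
\sum_{n<2N}p_n|\varphi_{n+1}-\varphi_n|\le2\E|\Lambda-\rho|+4\E|\rho-\E\rho| .
\end{equation}
Since $|D\rho|\le\kappa/\mu$, \eqref{eq:HS} bounds the last term by $C\eps N^{-1/2}$.

Let $\Delta(X)=\int r(x,X)D_xF\,\lambda(dx)$. The hypothesis reads $(\sR_11,DF)_{\sC_1}=0$, so $|\E\Delta|\le2\kappa\|DF\|_1\prec\eps N$. Moreover,
\[
D_y\Delta=\int r(x,X+y)\,D_xD_yF\,\lambda(dx)-\sK_1DF(X,y),
\]
so Proposition~\ref{prop:diff} and \eqref{eq:HS} give $\Var\Delta\prec N$. Expanding the exponential in $\Lambda$, we obtain
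\[
\E|\Lambda-\rho|\le\frac{|\theta|\,\E|\Delta|}{\mu\sqrt N}+\frac{\theta^2\|DF\|_2^2}{2\mu N}\prec|\theta|\bigl(\eps N^{-1/2}+N^{-1}\bigr)+\theta^2N^{-1}.
\]
Substituting into \eqref{eq:incr} and \eqref{eq:tele} proves the proposition.
\end{proof}

\subsubsection{Proof of Theorem \ref{thm:clt}}

\begin{proof}
\textbf{Part (i).}
Let $\varphi(\theta)=\E e^{i\theta W}$. Apply Proposition~\ref{prop:stein} to the real and imaginary parts of $\theta^{-2}e^{i\theta w}$. This gives $|\varphi'(\theta)+\sigma^2\theta\varphi(\theta)|\prec\theta^2N^{-1/2}$. Integrating the derivative of $e^{\sigma^2\theta^2/2}\varphi(\theta)$ proves the first bound.

For $1$-Lipschitz $g$ and $\xi\sim\mathcal N(0,\sigma^2)$, the equation $\sigma^2f'(w)-wf(w)=g(w)-\E g(\xi)$ has a solution with $\|f''\|_\infty\le2/\sigma^2$ \citep[Section 2]{Ross}. Proposition~\ref{prop:stein} then gives the Wasserstein bound.

\medskip\noindent\textbf{Part (ii).}
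Let $\mu=\mu_N$ and $c=\Cov(F,|X|)/\Var|X|$. Since $\Var F\prec N$ and $\Var|X|\ge N/2$, we have $|c|\prec1$. The function $F'=(F-c|X|)/(1+|c|)$ is an observable and is uncorrelated with $|X|$. It satisfies $(1+|c|)^2\Var F'=N\sigma_N^2$. On $\{|X|=N\}$, we have $(1+|c|)(F'-\E F')=F-a_N$. Apply part (i) and Proposition~\ref{prop:cond} to $F'$, with $\theta$ replaced by $(1+|c|)\theta$.
\end{proof}

\subsection{Proof of the kinetic limit}

\subsubsection{Proof of Theorem \ref{thm:main}(i)}

\begin{proof}
We may assume $\langle h_j\rangle=0$. By the Cram\'er--Wold device and scaling, it suffices to treat an observable $F=\sum_j\sum_ah_j(z_a^X(t_j))$. Given $|X|$, each particle has law $\pi$ at every time. Thus $\E_\mu[F\mid|X|]=0$, which gives $a_N=0$ and $\sigma_N^2=N^{-1}\Var_{\mu_N}F$.

We must pass from the activity $\mu_N$ to the activity $N$. With $\tilde n=|X|-\E_\mu|X|$,
\[
\mu\frac{d}{d\mu}\Var_\mu F=\E_\mu[F^2\tilde n]=\tfrac16\,\E_\mu\bigl[(F+\tilde n)^3-(F-\tilde n)^3-2\tilde n^3\bigr].
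\]
Proposition~\ref{prop:stein} with $f(w)=w^2/2$ shows that the third central moment of any observable is $\prec N$ in absolute value. This applies to $(F\pm|X|)/2$ and to $|X|$. Hence $|\Var_{\mu_N}F-\Var_{\mu=N}F|\prec\eps N$.

By \eqref{eq:bgss} and stationarity, $\sigma_N^2$ converges to the variance of $\sum_j\zeta_{t_j}(h_j)$. Theorem~\ref{thm:clt}(ii) completes the proof.
\end{proof}

\subsubsection{Proof of Theorem \ref{thm:main}(ii)}

\begin{proof}
Under $\Pp^{\can}$, write the velocities as $v_a=\bar v+\alpha\hat v_a$, where $\bar v=N^{-1}\sum_av_a$ and $\alpha^2=(dN)^{-1}\sum_a|v_a-\bar v|^2$. The configuration $\hat X$ with the same positions and velocities $\hat v_a$ has law $\Pp^{\mc}$ and is independent of $(\bar v,\alpha)$. The vector $\sqrt N(\bar v,\alpha-1)$ converges to a centered Gaussian vector with covariance $\operatorname{diag}(1,\dots,1,1/(2d))$. The two evolutions are related by
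\[
q_a(t)=\hat q_a(\alpha t)+t\bar v,\qquad v_a(t)=\bar v+\alpha\hat v_a(\alpha t).
\]
Let $\hat\zeta^N$ be the fluctuation field of $\hat X$, and fix $h\in C_c^\infty(\mathbb D)$. In this proof, constants may depend on $h$.

\medskip\noindent\textbf{Step 1: expansion in $(\bar v,\alpha)$.}
For $g\in C_c^\infty$, part (i) and the bound $|g(q,\bar v+\alpha v)-g(q,v)|\le C(|\bar v|+|\alpha-1|)$, valid for $(\bar v,\alpha)$ near $(0,1)$, show that $N^{-1}\sum_ag(\hat z_a(0))\to\langle g\rangle$ in probability. By independence and stationarity, the same holds at time $\alpha t$, uniformly in $t$.

Now expand $h(q+t\bar v,\bar v+\alpha v)$ to first order in $(\bar v,\alpha-1)$. Use $\langle\nabla_qh\rangle=0$, $\langle\nabla_vh\rangle=\langle vh\rangle$ and $\langle v\cdot\nabla_vh\rangle=\langle(|v|^2-d)h\rangle$. This gives
\begin{equation}\label{eq:mc}
\zeta^N_t(h)=\hat\zeta^N_{\alpha t}(h)+\xi_N(h)+o_P(1),\qquad
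\xi_N(h)=\sqrt N\,\bar v\cdot\langle vh\rangle+\sqrt N(\alpha-1)\langle(|v|^2-d)h\rangle .
\end{equation}
The convergence in probability is uniform over $t\le T$.

\medskip\noindent\textbf{Step 2: removal of the time change.}
Let $\tau_N=N^{-1/3}$ and $0\le\tau\le\tau_N$, and put $F=\sum_a[h(z_a^X(\tau))-h(a)]$. By \eqref{eq:HS} and \eqref{eq:gnz},
\[
\Var F\le2\,\E\sum_{a\in X}\bigl(F(X)-F(X\setminus\{a\})\bigr)^2 .
\]
A particle that does not collide during $[0,\tau]$ contributes $O(\tau^2)$. Any other particle contributes at most $C|A_\delta(X,a)|^2$. By Theorem~\ref{thm:influence} and Lemma~\ref{lem:linked}(iii), $\Var F\prec N\tau_N$. Theorem~\ref{thm:clt}(ii) then shows that $\zeta^N_\tau(h)-\zeta^N_0(h)\to0$ in $\Pp^{\can}$-probability, uniformly in $\tau\le\tau_N$.

Put $\omega(\tau)=\E\min\{1,|\hat\zeta^N_\tau(h)-\hat\zeta^N_0(h)|\}$. By stationarity, $\omega$ is even and subadditive. Applying \eqref{eq:mc} at the times $\tau$ and $0$ gives $\sup_{\tau\le\tau_N}\E\,\omega(\alpha\tau)\to0$. Average over $\tau\in[0,\tau_N]$ and restrict to $\alpha\in[1/2,2]$ to obtain $\tau_N^{-1}\int_0^{\tau_N/2}\omega\to0$. Averaging the inequality $\omega(\tau)\le\omega(\tau+\tau')+\omega(\tau')$ over $\tau'\in[0,\tau_N/4]$ then gives $\sup_{|\tau|\le\tau_N/4}\omega(\tau)\to0$.

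The variable $(\alpha-1)t$ is $O_P(N^{-1/2})$ and is independent of $\hat X$. We may therefore replace $\hat\zeta^N_{\alpha t}(h)$ by $\hat\zeta^N_t(h)$ in \eqref{eq:mc}.

\medskip\noindent\textbf{Step 3: identification of the limit.}
By independence,
\[
\E\exp\Bigl(i\sum_j\zeta^N_{t_j}(h_j)\Bigr)=\E\exp\Bigl(i\sum_j\hat\zeta^N_{t_j}(h_j)\Bigr)\;\E\exp\Bigl(i\sum_j\xi_N(h_j)\Bigr)+o(1).
\]
The left side converges by part (i). The field $\xi_N$ converges to a centered Gaussian field with covariance $\langle Pg\,Ph\rangle$, where $P=\Pi_{\can}-\Pi_{\mc}$. Thus the last factor has a nonzero limit, and we can divide by it. The semigroup $e^{t\mathcal L}$ and its adjoint fix the collision invariants, so
\[
\langle(e^{t\mathcal L}\Pi_{\can}g)\,\Pi_{\can}h\rangle-\langle Pg\,Ph\rangle=\langle(e^{t\mathcal L}\Pi_{\mc}g)\,\Pi_{\mc}h\rangle .
\]
This identifies the limiting characteristic function of $\hat\zeta^N$ and proves the theorem.
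\end{proof}

\subsection{Proof of auxiliary lemmas}\label{sec:aux}

\begin{proof}[Proof of Lemma \ref{lem:linked}]
Put $e_a=1+|v_a|^2$ and $\cE(S)=\sum_{a\in S}e_a$. The latter is conserved when $S$ evolves in isolation.

We begin with a volume bound. Fix two pairs $(S_1,S_1')$ and $(S_2,S_2')$ and a time interval $I$. Consider the translations of the first pair for which one of its paths is at distance exactly $\eps$ from a path of the second at some time in $I$. For two given paths, these translations form the image of $(s,\omega)\mapsto q_b(s)-q_a(s)+\eps\omega$. This map has Jacobian at most $\eps^{d-1}|v_a(s)-v_b(s)|\le N^{-1}e_a(s)e_b(s)$. Summing over all paths, we find that the translations have volume at most
\begin{equation}\label{eq:sweep}
cN^{-1}|I|\,\cE(S_1)\cE(S_2),\qquad c=4|\mathbb S^{d-1}| .
\end{equation}

Say that a pair is \emph{$s$-linked} if it is linked when $\delta$ is replaced by $s$. Fix the velocities of $k$ particles and a subset $K'$ of their indices. For an index set $K$, let $f_K(s)$ be the volume of the positions for which $(K,K\cap K')$ is admissible and $s$-linked. Then $f_K=1$ if $|K|=1$.

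For $|K|\ge2$, let $s_*\in(0,s]$ be the first time at which the pair is linked. Take a spanning forest of the contacts before $s_*$, extend it to a spanning tree by contacts at $s_*$, and delete one of the added edges. This splits $K$ into two parts $K_1,K_2$ that have no contact with each other before $s_*$, in either evolution. Each part therefore moves as in isolation until $s_*$ and is $s_*$-linked, and the two parts are in contact at $s_*$.

Fix the two parts up to translation, and let $s_1,s_2$ be their own linking times. Apply \eqref{eq:sweep} with $I=[\max(s_1,s_2),s]$ and integrate over the parts. This gives
\[
f_K(s)\le\frac cN\sum_{\{K_1,K_2\}}\cE(K_1)\cE(K_2)\int_0^sf_{K_1}(s')f_{K_2}(s')\,ds' .
\]
Let $\mathcal T(K)$ be the sum, over all trees on $K$, of $\prod_{\text{edges }ab}e_ae_b$. By Cayley's formula, $\mathcal T(K)=\cE(K)^{|K|-2}\prod_{a\in K}e_a$. Deleting an edge from a tree shows that
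\[
\sum_{\{K_1,K_2\}}\cE(K_1)\cE(K_2)\mathcal T(K_1)\mathcal T(K_2)=(|K|-1)\mathcal T(K).
\]
By induction, $f_K(s)\le(cs/N)^{|K|-1}\mathcal T(K)$.

Now use $\cE^{k-2}\le k!\,8^k\exp(\cE/8)$, sum over the $2^k$ choices of $K'$, and integrate the velocities. Since $\mu\le2N$ and $\int(1+|v|^2)\exp(|v|^2/4)M(v)\,dv<\infty$, there is $C_0=C_0(d)\ge1$ such that
\begin{equation}\label{eq:tree}
\frac1{k!}\int\sum_{S'\subset S}\mathbf 1\{(S,S')\text{ is $s$-linked}\}\exp(\cE(S)/8)\,d\lambda^{\otimes k}\le NC_0^ks^{k-1},
\end{equation}
where $S$ is the set of the $k$ integration variables. Choose $\delta=1/(2C_0)$. At $s=\delta$, the sum of \eqref{eq:tree} over $k$ is at most $2C_0N$.

By \eqref{eq:gnz}, the factorial moment measures of $\Pp$ are bounded by $\lambda^{\otimes k}$. Hence a linked set with more than $\ell$ points exists with probability at most $2C_0N\exp(-\ell/8)$, which proves (i). A particle that collides during $[0,\tau]$ belongs to a $\tau$-linked set of size $k\ge2$. Since $\sum_{k\ge2}kNC_0^k\tau^{k-1}\le CN\tau$, this proves (iii).

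For (ii), choose for each $a\ge2$ the earlier pair $b(a)$ that it touches. There are $(p-1)!$ choices. The sets $S_a$ are disjoint and their initial distances exceed $\eps$, so touching forces a distance of exactly $\eps$ at some time. Bound the expected number of chains by an integral against the product of the intensities of $p$ linked pairs. Each intensity is translation invariant. Averaging over the translations of $S_p,S_{p-1},\dots,S_2$ in this order, \eqref{eq:sweep} gives the factor
\[
\prod_{a\ge2}c\delta N^{-1}\cE(S_a)\cE(S_{b(a)})\le C_pN^{1-p}\prod_a\exp(\cE(S_a)/8).
\]
By \eqref{eq:tree}, $\E\chi_p\le C_pN^{1-p}(2C_0N)^p$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:witness}]
We may replace $(Y,B)$ by $(H,H\cap B)$. The set $U$ is a nonempty proper subset of $H$, and $\Gamma(H)\cup\Gamma(B)$ is connected. Hence $U$ is a union of clusters for exactly one of $H$ and $B$. Equivalently, exactly one of the isolated evolutions of $H\setminus U$ and $B\setminus U$ touches that of $U$. Choose a touching particle, and let $S$ be its block in $(H\setminus U,B\setminus U)$. The touching trajectory is a path of $(S,S\cap B)$. If $S\subset B$, this particle would move identically in both evolutions, and both would touch $U$. Thus $S\not\subset B$.
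\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:flip}]
Split each $\nu_X$ into its two parts and apply \eqref{eq:gnz} to the flips that belong to $X$. This gives
\[
\int g\,d\Omega_p=\sum_{I'\subset\{1,\dots,p\}}\E\int g\bigl(X\cup\{x_i:i\in I'\},\mathbf x\bigr)\,\mathbf 1\{X+x_1+\dots+x_p\text{ admissible}\}\,\lambda^{\otimes p}(d\mathbf x).
\]
The map in the lemma permutes the terms through $I'\mapsto I'\triangle I$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:super}]
Let $A=A_T(X,x)$. For each $Y\in\{X,X+x,X+y,X+x+y\}$, call the particles with labels in $A$ \emph{inner} and the others \emph{outer}. Let $\mathcal J(Y)$ be the list of triples $(s,q,\xi)$ such that, at time $s\le T$, an outer particle at position $q$ collides with an inner particle and its velocity jumps by $\xi$.

The outer trajectories determine $\mathcal J(Y)$, since it records their velocity jumps that occur without contact with another outer particle. The inner trajectories also determine it. Indeed, an inner particle at $q'$ whose velocity jumps by $-\xi$ without contact with another inner particle has its partner at $q=q'+\eps\xi/|\xi|$.

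By the definition of $A$, the outer trajectories agree in $X$ and $X+x$. By hypothesis, the inner trajectories agree in $X$ and $X+y$, and also in $X+x$ and $X+x+y$. Thus all four lists coincide.

The outer particles of $X+y$ and of $X+x+y$ therefore start from the same states, collide elastically among themselves, and receive the same prescribed impulses. By induction over the finitely many collision times, their trajectories agree. In $F(X+x+y)-F(X+y)-F(X+x)+F(X)$, the outer terms cancel under the insertion of $x$, and the inner terms cancel under the insertion of $y$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:HS}]
Since $|X|$ is bounded, each $\sG_k$ is a bounded Markov generator. By \eqref{eq:gnz} it is reversible for $\sC_k$, where $\sC_0=\Pp$. Hence $(k-\sG_k)^{-1}$ has norm at most $1/k$ on every $L^p(\sC_k)$ for $k=1,2$. The operator $\sK_k$ has a nonnegative symmetric kernel with row sums at most $k\kappa$, so its norm is at most $k\kappa$. A Neumann series gives $\|\sR_k\|\le1/(k(1-\kappa))\le2$. Moreover, $\sR_11=1-\sR_1\sK_11$, so $|\sR_11-1|\le2\kappa$.

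Next we have the commutation relations
\begin{equation}\label{eq:comm}
D(-\sG_0u)=(1-\sG_1+\sK_1)Du,\qquad D^2(-\sG_0u)=(2-\sG_2+\sK_2)D^2u-\mathsf JDu,
\end{equation}
where $\mathsf Jg(X,x,y)=\int_{x'\sim x,\,x'\sim y}r(x',X)g(X,x')\,\lambda(dx')$. To verify them, expand the differences of $\sG_0u$ and sort the terms as follows.
\begin{itemize}
\item Deaths in $X$ and births that overlap no inserted point give $\sG_1Du$ and $\sG_2D^2u$.
\item Deaths of inserted points give $-Du$ and $-2D^2u$.
\item Births that overlap exactly one inserted point give $-\sK_1Du$ and $-\sK_2D^2u$.
\item Births that overlap both inserted points give $\mathsf JDu$.
\end{itemize}

By \eqref{eq:gnz}, $\E[H(-\sG_0u)]=(Du,DH)_{\sC_1}$. Taking $H=-\sG_0u$ and using \eqref{eq:comm}, we obtain
\[
\E(\sG_0u)^2\ge(1-\kappa)\|Du\|_2^2=(1-\kappa)\,\E[u(-\sG_0u)].
\]
Thus the spectrum of $-\sG_0$ lies in $\{0\}\cup[1-\kappa,\infty)$. Its kernel consists of the constants, since $Du=0$ implies $u(X)=u(\varnothing)$. We can therefore solve $-\sG_0u=F-\E F$ in $L^2(\Pp)$.

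The first relation in \eqref{eq:comm} gives $Du=\sR_1DF=G$, which proves \eqref{eq:HS}. The second gives $DG=\sR_2(D^2F+\mathsf JG)$. By Jensen's inequality, $\|\mathsf JG\|_p^p\le\kappa^{p+1}\|G\|_p^p$, and the last assertion follows.
\end{proof}

\end{document}
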